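\documentclass[leqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)}}
\numberwithin{equation}{section}

\newtheorem{ThmAlpha}{Theorem}
\renewcommand{\theThmAlpha}{\Alph{ThmAlpha}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem{recollection}[equation]{Recollection}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{warning*}{Warning}

\newcommand{\SH}{\mathrm{SH}}
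\newcommand{\unit}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\hh}{\mathrm{h}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{A Valuative Criterion for Integral Motivic Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F42, 12J20, 13A18, 14L24, 18G80}

\begin{abstract}
We study dualizability in the stable motivic homotopy category $\SH(k)$ of a perfect field of characteristic $p$, without inverting $p$. We show that it is a local question, which can be tested on valuation rings of rank one. In particular, the hypothesis of resolution of singularities in the duality theorems of Voevodsky and Riou can be replaced by a weak form of local uniformization. We then verify the local condition when $p>(d+1)!$, and conclude unconditionally that every smooth variety of dimension at most $d$ is dualizable in that range. The proof combines Milnor excision, ultrapowers of valued fields, and geometric invariant theory over a valuation ring. It does not construct any resolution of singularities. The problem for smaller primes is left open.
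\end{abstract}

\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}\label{sec:intro}

\subsection{Overview}

The suspension spectrum of a compact manifold, with or without boundary, is dualizable. This one fact accounts for the finiteness, K\"unneth, and biduality theorems satisfied by its cohomology theories. The algebro-geometric counterpart of the category of spectra is the category $\SH(k)$ of motivic spectra over a field $k$. Here the suspension spectrum $\Sigma^\infty X_+$ of a smooth \emph{projective} variety is always dualizable, see \cite{Ayo07,Rio05}. For open varieties one has the following result of Riou \cite{Rio05}, modelled on Voevodsky's duality theorem for geometric motives \cite{Voe00}.

\begin{theorem*}[Motivic Spanier--Whitehead Duality]
If $k$ has characteristic zero, then $\Sigma^\infty X_+$ is dualizable for every smooth $k$-variety $X$. Equivalently, the compact objects of $\SH(k)$ form a rigid symmetric monoidal category.
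\end{theorem*}

The proof builds $\Sigma^\infty X_+$ out of smooth projective varieties by resolving singularities, and it applies over any perfect field which admits such resolutions. Without them, one is left with the following problem.

\begin{question*}
Let $k$ be a perfect field of characteristic $p>0$. Is $\Sigma^\infty X_+\in\SH(k)$ dualizable for every smooth $k$-variety $X$?
\end{question*}

The answer is positive after inverting $p$, by Gabber's refinement of de Jong's alterations; see Riou's appendix to \cite{LYZ19}, as well as \cite{Kel17,EK20}. Integrally, the resolution theorem of Cossart--Piltant \cite{CP} covers $\dim X\le 3$. Perfectness cannot be omitted, since the complement of a purely inseparable point in $\bb A^1$ is not dualizable \cite[Example 5.16]{AMK26}. A stronger statement for $\mathrm{kgl}$-motives is conjectured by Annala--Satriano--Sundbo \cite[\S 3]{ASS26}, who deduce it from weak resolution of singularities.

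The goal of this paper is to detach the question from global resolution. Our first main result answers it in every dimension, apart from finitely many primes in each.

\begin{ThmAlpha}\label{thm:A}
Let $k$ be a perfect field of characteristic $p>(d+1)!$, and let $f\colon X\to\Spec k$ be separated, of finite type, and of dimension at most $d$. Then $f_!\unit$ is dualizable in $\SH(k)$. If $X$ is smooth, then $\Sigma^\infty X_+$ is dualizable as well.
\end{ThmAlpha}

The second holds at all primes and says that the question is local for the valuations of $X$. We write $M^\vee$ for the internal mapping object from $M$ to $\unit$. A $k$-algebra is \emph{ind-smooth} if it is a filtered colimit of smooth $k$-algebras.

\begin{ThmAlpha}\label{thm:B}
Let $k$ be a perfect field of characteristic $p>0$.
\begin{enumerate}
\item Every compact object of $\SH(k)$ is dualizable if and only if the base change map $(M^\vee)_V\to (M_V)^\vee$ is an equivalence for every compact $M\in\SH(k)$ and every valuation ring $V\supseteq k$ of rank one.
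\item Suppose that every valuation ring $V\supseteq k$ whose fraction field is finitely generated of transcendence degree at most $d$ is ind-smooth. Then the conclusions of Theorem~\ref{thm:A} hold in dimension at most $d$.
\end{enumerate}
\end{ThmAlpha}

The hypothesis in (b) is the weak form of Zariski's local uniformization conjecture discussed in \cite{AD21}. It concerns one valuation at a time, it allows smooth charts of arbitrary dimension, and it imposes no normal crossings condition.

\begin{warning*}
We do not answer the Question for $d\ge4$ and $p\le(d+1)!$. In that range we only obtain the reduction given by Theorem~\ref{thm:B}. Nor do we show that $\Sigma^\infty X_+$ lies in the thick subcategory generated by twists of smooth projective varieties.
\end{warning*}

\subsection{Excisive theories}

The failure of $M^\vee$ to commute with base change along $T\to\Spec k$ defines a spectrum $E_M(T)$, which vanishes when $T$ is smooth. As a functor of $T$ it is finitary and satisfies cdh descent, by a theorem of Cisinski \cite{Cis13}. It also satisfies Milnor excision, by a theorem of Elmanto--Hoyois--Iwasa--Kelly \cite{EHIK21b}. We call a functor with these properties an \emph{excisive theory} (Definition~\ref{def:theory}). For a projective scheme $f\colon X\to\Spec k$ and $M=f_*\unit$, the vanishing of $E_M(X)$ produces a coevaluation map for $M$. Theorem~\ref{thm:A} is therefore a consequence of the next result, in which neither $\bb A^1$-invariance nor transfers play a role.

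\begin{ThmAlpha}\label{thm:C}
Let $k$ be perfect of characteristic $p>(d+1)!$, and let $E$ be an excisive theory over $k$ which vanishes on smooth $k$-schemes. Then $E$ vanishes on all valuation rings of transcendence degree at most $d$ over $k$, and on all $k$-schemes of finite type and dimension at most $d$.
\end{ThmAlpha}

The proof first passes to an ultrapower of a valuation ring and uses excision to discard its infinitesimal and its infinite scales. What remains contains a large perfect field of constants $C$. Over the valuation ring of $C$ we then follow the strategy of Deligne's finiteness theorems \cite{Del77}: induction concentrates $E$ at closed points, and a global vanishing statement kills what is left. Ultraproducts and excision for valuation rings are the basic tools of Bhatt--Mathew \cite{BM21} and of \cite{EHIK21a}.

\subsection{Elimination of ramification}

For Deligne's strategy to apply, a valuation must be centered, after henselization, on \emph{some} smooth scheme, at a point of the largest possible dimension. This smooth scheme need not dominate any prescribed model. What is required is thus a version of Kuhlmann's problem of eliminating ramification \cite{Kuh00}. We solve it over the fields $C$ just mentioned, which we call \emph{adequate} (Definition~\ref{def:adequate}).

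\begin{ThmAlpha}\label{thm:D}
Let $C$ be an adequate valued field of characteristic $p>(d+1)!$, and let $K$ be a finitely generated valued extension of $C$ of transcendence degree $d\ge1$. Then there is a transcendence basis $x_1,\dots,x_d$ in the valuation ring of $K$ such that $K$ lies in the strict henselization of $C(x_1,\dots,x_d)$ and the residues of the $x_i$ contain a transcendence basis of the residue field extension.
\end{ThmAlpha}

The constant $(d+1)!$ is Mumford's bound for the multiplicity of a semistable singularity \cite[\S3]{Mum77}, and our estimate is an adaptation of his. The principle that points of minimal norm in an orbit have semistable reduction appears in work of Burnol \cite{Bur92} and Zhang \cite{Zha96}. The closest recent work we know of is in \cite{Rep26}, where modifications of a variety with multiplicities at most $d!$ are obtained by projecting one factor of a product of projective spaces while fixing the other, and are used to construct maps of bounded local degree. We use the same two-factor device. Any weak resolution theorem drawn from such bounds gives dualizability in its own range of primes, by Riou's argument. The local approach needs only one multiplicity bound, for the special fiber of a model over a valuation ring, and requires no control of branch loci.

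\subsection{Outline of present work}

Section~\ref{sec:theories} introduces excisive theories and explains how their vanishing is detected. Section~\ref{sec:ultra} treats ultrapowers and constructs adequate fields. In Section~\ref{sec:models} we build models of bounded multiplicity and prove Theorem~\ref{thm:D}. Section~\ref{sec:vanishing} contains the proof of Theorem~\ref{thm:C}. Motivic spectra enter only in Section~\ref{sec:duality}, where we deduce Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection{Conventions and Notation}

\begin{enumerate}
\item Throughout, $k$ is a perfect field of characteristic $p>0$. All schemes are quasicompact and quasiseparated, and we write $E(A)$ for $E(\Spec A)$.
\item A morphism $T'\to T$ is \emph{projective} if $T'$ is a closed subscheme of some $\bb P^n_T$. A scheme is \emph{essentially of finite type} over a ring if it is covered by spectra of localizations of finitely generated algebras.
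\item A \emph{valued field} is a field $K\supseteq k$ with a nontrivial real-valued nonarchimedean absolute value which is trivial on $k$. We write $K^\circ$, $\fm_K$, $\wt K$, $K^{\hh}$, and $K^{\sh}$ for its valuation ring, maximal ideal, residue field, henselization, and strict henselization. Valuation \emph{rings} may have any rank.
\item $\Hom$ denotes a mapping spectrum, and $M_T$ the pullback of a motivic spectrum $M$ to $T$.
\end{enumerate}

\tableofcontents

\section{Excisive Theories}\label{sec:theories}

This section collects the formal properties of the functors we study. The arguments are variants of standard ones, compare \cite[\S2]{EHIK21a}. We include them because we need to keep track of transcendence degrees.

\subsection{Basic notions}

\begin{definition}\label{def:theory}
A \emph{theory} over a ring $O$ is a presheaf of spectra $E$ on $O$-schemes with the following properties.
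\begin{enumerate}
\item $E$ is \emph{finitary}: it takes cofiltered limits with affine transition maps to colimits.
\item $E$ is a Nisnevich sheaf.
\item Let $Z\subseteq T$ be a closed subscheme with quasicompact complement, and let $T'\to T$ be projective and an isomorphism over $T\setminus Z$. Then $E(T)\simeq E(T')\times_{E(T'\times_TZ)}E(Z)$.
\end{enumerate}
It is \emph{excisive} if moreover the following holds.
\begin{enumerate}[resume]
\item For each valuation ring $R$ over $O$ and each prime $\fp\subset R$, we have $E(R)\simeq E(R_\fp)\times_{E(\kappa(\fp))}E(R/\fp)$.
\end{enumerate}
\end{definition}

Taking $T'=\varnothing$ in (c) shows that $E(T)\simeq E(T_{\mathrm{red}})$.

\begin{recollection}\label{rec:indsmooth}
As $k$ is perfect, fields and discrete valuation rings containing $k$ are ind-smooth by Popescu's theorem \cite{Pop86}. Temkin's theorem \cite[Theorem 1.3.2]{Tem13} says that a valuation centered on an affine $k$-variety $X$ is centered on a smooth variety over $X$ whose function field is purely inseparable over that of $X$. Hence perfect valuation rings containing $k$ are ind-smooth, as observed in \cite{AD21}. Smooth algebras over ind-smooth algebras are ind-smooth, and so are their localizations. A theory over $k$ which vanishes on smooth schemes vanishes on all of these rings.
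\end{recollection}

\begin{lemma}\label{lem:split}
Let $E$ be an excisive theory which vanishes on fields, and let $\fp\subseteq\fq$ be primes of a valuation ring $R$. The natural map
\[
E(R)\to E(R_\fp)\oplus E(R_\fq/\fp)\oplus E(R/\fq)
\]
is an equivalence.
\end{lemma}
\begin{proof}
Apply (d) to the pair $(R,\fq)$ and then to the pair $(R_\fq,\fp)$.
\end{proof}

\subsection{Detecting vanishing}

In this subsection $O$ is a field or a valuation ring of rank one.

\begin{notation}\label{not:delta}
For a field $L$ over $O$ lying over $s\in\Spec O$, put
\[
\delta(L)=\trdeg(L/\kappa(s))+\dim\overline{\{s\}}.
\]
For $T$ essentially of finite type over $O$, let $\delta(T)$ be the maximum of $\delta(\kappa(t))$ over $t\in T$. The space of $T$ is noetherian, being a union of at most two noetherian fibers. The function $t\mapsto\delta(\kappa(t))$ drops strictly under proper specialization. This is clear within a fiber. Across fibers it follows by dominating with a valuation ring, since residue transcendence degree is bounded by transcendence degree. In particular $\dim T\le\delta(T)$.
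\end{notation}

\begin{recollection}\label{rec:ss}
If $T$ has Krull dimension at most $n$, then its Zariski and Nisnevich $\infty$-topoi have homotopy dimension at most $n$ \cite[\S3]{CM21}. For either topology there is thus a convergent spectral sequence
\[
H^a(T,\underline{\pi}_bE)\Rightarrow\pi_{b-a}E(T),
\]
concentrated in $0\le a\le n$, where $\underline\pi_bE$ denotes the homotopy sheaf.
\end{recollection}

\begin{proposition}\label{prop:detect}
Let $E$ be a theory over $O$, and let $T$ be essentially of finite type over $O$ with $\delta(T)\le n$. Suppose that $E(R)=0$ for every henselian valuation ring $R$ over $T$ with $\delta(\Frac R)\le n$. Then $E(T)=0$.
\end{proposition}
\begin{proof}
We induct on $\delta(T)$. By Zariski descent, nil-invariance, and (c) applied to irreducible components, we may assume that $T$ is affine and integral. Let $T_I$ be the blow-up of a nonzero finitely generated ideal $I$. These form a cofiltered system. Both $V(I)$ and its preimage in $T_I$ have smaller $\delta$, so $E(T)\simeq E(T_I)$ by (c) and induction. Since $\dim T_I\le n$ for all $I$, it suffices by Recollection~\ref{rec:ss} to show that
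\begin{equation}\label{eq:colim}
\colim_I H^a_{\mathrm{Nis}}(T_I,\underline\pi_bE)=0\qquad\text{for all }a,b.
\end{equation}

Let $U\to T_I$ be \'etale and let $e\in\pi_bE(U)$. For $T_J$ dominating $T_I$, put $U_J=U\times_{T_I}T_J$, and let $F_J\subseteq U_J$ be the set of points $u$ such that $e$ is nonzero on $\cO^{\hh}_{U_J,u}$. If $u\notin F_J$, then $e$ vanishes on an \'etale neighborhood of $u$ with trivial residue extension. This neighborhood has a section over a nonempty open subset of $\overline{\{u\}}$, and that subset is constructible and disjoint from $F_J$. Hence the $F_J$ form an inverse system of compact Hausdorff spaces in the constructible topology.

Suppose all $F_J$ are nonempty, and choose compatible points $u_J\in F_J$, with images $t_J\in T_J$. Then $\colim\cO_{T_J,t_J}$ is a valuation ring of the function field of $T$. The ring $R=\colim\cO^{\hh}_{U_J,u_J}$ is henselian local and ind-\'etale over it. So $R$ is a henselian valuation ring with $\delta(\Frac R)=\delta(T)$ on which $e$ is nonzero, contrary to the hypothesis.

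Thus some $F_J$ is empty, which means that $e$ is Nisnevich locally zero on $U_J$. Every class in \eqref{eq:colim} is represented by a cocycle on a hypercover by quasicompact \'etale schemes. Such a cocycle is locally given by finitely many elements $e$ as above, so it vanishes over some $T_J$.
\end{proof}

\begin{lemma}\label{lem:sky}
Let $E$ be a theory over $O$ and let $Y$ be essentially of finite type over $O$. If $E(\cO_{Y,y})=0$ for every non-closed point $y$, then $\pi_*E(Y)\cong\bigoplus_{y}\pi_*E(\cO_{Y,y})$, the sum being over the closed points.
\end{lemma}
\begin{proof}
The support of a local section of a Zariski homotopy sheaf of $E$ is locally closed and consists of closed points of the noetherian space $Y$, so it is finite. These sheaves are therefore direct sums of skyscrapers and have no higher cohomology. Now apply Recollection~\ref{rec:ss}.
\end{proof}

\section{Ultrapowers and Perfect Constants}\label{sec:ultra}

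Here we show that a valued field can be enlarged so as to contain a very large perfect subfield, without killing any class in an excisive theory.

\subsection{Metric ultrapowers}

\begin{construction}\label{cons:ultra}
Fix a nonprincipal ultrafilter $\cU$ on $\bb N$. For a valued field $K$, let $\Omega_K$ be the ring of bounded sequences $(x_i)$ in $K$ modulo those with $\lim_\cU|x_i|=0$. With the absolute value $\lim_\cU|x_i|$, this is a complete, hence henselian, valued field containing $K$.
\end{construction}

\begin{proposition}\label{prop:inject}
Let $E$ be an excisive theory over $k$ which vanishes on fields. For every valued field $K$, the map $\pi_*E(K^\circ)\to\pi_*E(\Omega_K^\circ)$ is injective.
\end{proposition}
\begin{proof}
Let $R=\colim_{I\in\cU}(K^\circ)^I$ be the ordinary ultrapower, which is a valuation ring. Each diagonal map $K^\circ\to(K^\circ)^I$ has a retraction, so $\pi_*E(K^\circ)\to\pi_*E(R)$ is injective. Consider the primes
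\[
\fp=\{x\in R\mid{\textstyle\lim_\cU}|x_i|=0\}\subset\fq=\{x\in R\mid{\textstyle\lim_\cU}|x_i|<1\}.
\]
Then $R_\fq/\fp=\Omega_K^\circ$. The map $K^\circ\to R_\fp$ factors through the field $K$, and the map $K^\circ\to R/\fq$ factors through the field $\wt K$. In the decomposition of Lemma~\ref{lem:split}, classes from $E(K^\circ)$ therefore have zero first and third components.
\end{proof}

\subsection{Adequate fields}

\begin{definition}\label{def:adequate}
A valued field $C$ is \emph{adequate} if the following conditions hold.
\begin{enumerate}
\item $C$ is perfect, $|C^\times|=\bb R_{>0}$, and $\wt C$ is infinite.
\item Let $f_1,f_2,\dots\in C[X_1,\dots,X_n]$ and $r_1,r_2,\dots\in\bb R_{\ge0}$. If any finitely many of the inequalities $|f_j(x)|\le r_j$ have a common solution $x\in(C^\circ)^n$, then all of them do.
\end{enumerate}
\end{definition}

Condition (b) is a strong form of extremality. That saturation produces extremal fields of rank one was shown by Anscombe--Kuhlmann \cite{AK16}.

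\begin{lemma}\label{lem:adequate}
If $|K^\times|$ is dense in $\bb R_{>0}$, then $C=\bigcap_m(\Omega_K)^{p^m}$ is adequate.
\end{lemma}
\begin{proof}
The field $C$ is perfect and contains $k$. It also contains the class of every bounded sequence $(x_i)$ with $x_i\in K^{p^{m(i)}}$, provided that $m(i)\to\infty$ along $\cU$. Given $r>0$, density allows us to choose $x_i\in K^{p^i}$ with $|x_i|<r$ and $|x_i|\to r$. So $|C^\times|=\bb R_{>0}$. For $r=1$, the resulting element $x$ satisfies $|f(x)|=1$ for each nonzero $f\in k[X]$. Its residue is thus transcendental over $k$, which proves (a).

For (b), represent the coefficients of $f_j$ by bounded sequences, giving polynomials $f_{j,i}$ over $K$. Let $x^{(m)}\in(C^\circ)^n$ solve the first $m$ inequalities, and represent it by vectors $x^{(m)}_i\in(K^{p^m})^n$. The set
\[
I_m=\bigl\{i\ge m\ \big|\ \|x_i^{(m)}\|\le1+\tfrac1m\text{ and }|f_{j,i}(x_i^{(m)})|\le r_j+\tfrac1m\text{ for }j\le m\bigr\}
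\]
belongs to $\cU$. Let $m(i)$ be the largest $m$ with $i\in I_m$ and put $x_i=x_i^{(m(i))}$. If there is no such $m$, put $x_i=0$. Since $m(i)\to\infty$ along $\cU$, the sequence $(x_i)$ defines a point of $(C^\circ)^n$, and this point solves every inequality.
\end{proof}

\section{Models of Bounded Multiplicity}\label{sec:models}

This section is devoted to the proof of Theorem~\ref{thm:D}. Fix an adequate field $C$, put $O=C^\circ$, and let $K/C$ be a finitely generated extension of transcendence degree $d\ge1$. No absolute value on $K$ and no restriction on $p$ are needed before Subsection~\ref{ssec:ram}.

\begin{construction}\label{cons:model}
Let $A\subset K$ be the $O$-submodule spanned by elements $a_0=1,a_1,\dots,a_s$ which generate the field $K$ over $C$. For a nonzero submodule $\Lambda\subset K$ with $n$ generators, set
\[
X_\Lambda=\Proj\bigoplus_{j\ge0}(\Lambda A)^j\ \subseteq\ \bb P^{n-1}_O\times_O\bb P^s_O,
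\]
where products of submodules are formed in $K$. This is an integral flat projective $O$-scheme with function field $K$. Its special fiber $X_\Lambda\otimes\wt C$ has pure dimension $d$ \cite[Tag 0B2J]{Stacks}.
\end{construction}

\begin{theorem}\label{thm:mult}
For each $A$ there is a $\Lambda$ such that all local rings of $X_\Lambda\otimes\wt C$ have multiplicity at most $(d+1)!$.
\end{theorem}

We will find $\Lambda$ by minimizing the norm of a Hilbert point. We first gather the necessary ingredients.

\subsection{Numerical preliminaries}

\begin{lemma}\label{lem:macaulay}
There is an integer $m\ge1$ such that every noetherian local ring $(B,\fm)$ of dimension $d$ and multiplicity greater than $(d+1)!$ satisfies
\[
\sum_{j=1}^m\length(B/\fm^j)>m(m^d+1)+1.
\]
\end{lemma}
\begin{proof}
Put $e=(d+1)!+1$ and $H(j)=\dim\fm^j/\fm^{j+1}$. We claim that for $j\ge e$,
\begin{equation}\label{eq:macaulay}
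H(j)\ge\sum_{i=j-e+1}^{j}\binom{i+d-1}{i}.
\end{equation}
The right side is written in its $j$th Macaulay representation. If $H(j)=\sum_{i\le j}\binom{c_i}{i}$ were smaller, its representation would be lexicographically smaller. We would then have $c_i-i\le d-1$ for all $i$, with equality for fewer than $e$ indices. Iterating Macaulay's growth bound \cite[Theorem 4.2.10]{BH98} gives $H(j+t)\le\sum_i\binom{c_i+t}{i+t}$ for all $t\ge0$. Letting $t\to\infty$ shows that $B$ has multiplicity less than $e$, a contradiction.

Summing \eqref{eq:macaulay} twice gives a lower bound of the form $e\,m^{d+1}/(d+1)!-c\,m^d$ for the sum in the statement, where $c$ depends only on $d$. As $e>(d+1)!$, any large $m$ will do.
\end{proof}

\begin{notation}
Fix such an $m$, and put $\mu=m^d+1$ and $\nu=m\mu+1$. For a finite-dimensional $C$-subspace $U\subset K$, let $h(U)=\dim_C(UA)^m$.
\end{notation}

\begin{lemma}\label{lem:subspace}
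There is a nonzero finite-dimensional subspace $U\subset K$ such that
\[
h(U)-h(U')\le\mu\,(\dim U-\dim U')\qquad\text{for all subspaces }U'\subseteq U.
\]
\end{lemma}
\begin{proof}
Let $U_N$ be the $C$-span of $A^N$. For large $N$, its dimension is a polynomial in $N$ of degree $d$. Since $h(U_N)=\dim U_{m(N+1)}$, the ratio $h(U_N)/\dim U_N$ tends to $m^d<\mu$. Fix $N$ with $h(U_N)<\mu\dim U_N$, and choose $U\subseteq U_N$ maximizing the integer $\mu\dim U-h(U)$. The maximum is positive, so $U\ne0$.
\end{proof}

\subsection{Hilbert points of minimal norm}

\begin{recollection}\label{rec:kempf}
We use the following case of Kempf's theorem \cite[Theorem 4.2, Corollary 4.3]{Kem78}. Let $F$ be a perfect field, $\xi$ a vector in a finite-dimensional representation of $\GL_{n,F}$, and $S$ a closed invariant subvariety defined over $F$. If the closure of the orbit of $\xi$ meets $S$ over an algebraic closure of $F$, then there is a cocharacter $\lambda$ defined over $F$ such that $\lim_{\tau\to0}\lambda(\tau)\xi$ exists and lies in $S$.
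\end{recollection}

\begin{construction}\label{cons:hilb}
Let $U$ be as in Lemma~\ref{lem:subspace}, with basis $u=(u_1,\dots,u_n)$, and put $h=h(U)$. Let $P$ be the module of forms of bidegree $(m,m)$ in $O[X_1,\dots,X_n;Y_0,\dots,Y_s]$. The group $\GL_n$ acts on linear maps $\varphi$ out of $P$ by $(g\varphi)(F)=\varphi(F(gX,Y))$. This defines a representation
\[
W=\bigl({\textstyle\bigwedge^h}P\bigr)^\vee\otimes{\det}^{-\nu}
\]
over $O$. It has a basis of weight vectors indexed by the sets of $h$ monomials. We give $W_C$ the maximum norm for this basis, which is invariant under $\GL_n(O)$.

A surjection $\varphi$ from $P$, or from a base change of $P$, onto a free module of rank $h$ determines a vector $\bigwedge^h\varphi$ in the corresponding base change of $W$, well defined up to a unit. Let $\Phi\in W_C$ be such a vector for the surjection $P_C\to(UA)^m$ given by $X_i\mapsto u_i$, $Y_j\mapsto a_j$. Then $g\Phi$ is a vector attached in the same way to the basis $gu$. Finally, $\GL_n$ acts on the matrix space $\Mat_n$ by left multiplication.
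\end{construction}

\begin{lemma}\label{lem:weight}
Let $F$ be a field over $O$ and $\varphi\colon P_F\to Q$ a surjection with $\dim Q=h$. Let $\lambda(\tau)=\operatorname{diag}(\tau^{w_1},\dots,\tau^{w_n})$ with all $w_i\ge0$. Give $X_i$ weight $w_i$ and $Y_j$ weight zero, and let $Q_{\le\ell}\subseteq Q$ be spanned by the images of the monomials of weight at most $\ell$. Then the lowest power of $\tau$ in $\lambda(\tau)\cdot\bigwedge^h\varphi$ has exponent
\[
\sum_{\ell\ge0}\dim(Q/Q_{\le\ell})-\nu\sum_iw_i.
\]
\end{lemma}
\begin{proof}
The nonzero coordinates of $\bigwedge^h\varphi$ are indexed by the sets of monomials mapping to a basis of $Q$. Such a set has at least $\dim(Q/Q_{\le\ell})$ elements of weight greater than $\ell$, with equality for all $\ell$ if the basis is adapted to the filtration. So the first sum is the least possible total weight. The second term comes from the twist.
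\end{proof}

\begin{proposition}\label{prop:min}
The function $g\mapsto\|g\Phi\|$ attains its infimum on $\Mat_n(O)\cap\GL_n(C)$.
\end{proposition}
\begin{proof}
We first show that the closure $Z$ of the orbit of $(1,\Phi)\in\Mat_{n,C}\times W_C$ does not meet $\{\det=0\}\times W_C$. Suppose it does, and choose $\lambda$ by Recollection~\ref{rec:kempf}. After changing the basis of $U$ we may assume that $\lambda$ is diagonal. The condition on the first factor says that its weights $w_i$ are nonnegative and not all zero. Let $U_{\le j}$ be the span of the $u_i$ with $w_i\le j$, and let $Q=(UA)^m$. Then $Q_{\le\ell}\supseteq(U_{\le j}A)^m$ whenever $mj\le\ell$. Lemma~\ref{lem:subspace} gives
\[
\sum_{\ell\ge0}\dim(Q/Q_{\le\ell})\le m\sum_{j\ge0}\bigl(h(U)-h(U_{\le j})\bigr)\le m\mu\sum_{j\ge0}\dim(U/U_{\le j})=m\mu\sum_iw_i<\nu\sum_iw_i.
\]
By Lemma~\ref{lem:weight}, $\lambda(\tau)\Phi$ has no limit, which is a contradiction.

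Hence $\det$ is a unit on $Z$, so $\det(g)^{-1}$ is a polynomial in the coordinates of $g$ and $g\Phi$. There is therefore a $b\in C^\times$ such that $|\det g|\ge|b|$ whenever $g\in\Mat_n(O)\cap\GL_n(C)$ and $\|g\Phi\|\le\|\Phi\|$. Let $\rho$ be the infimum in question. The vector $\Psi(g)=\det(g)^\nu\, g\Phi$ is polynomial in $g$. Consider the system
\[
z\det g=b,\qquad\|(z/b)^\nu\Psi(g)\|\le\rho+1/j\quad(j\ge1)
\]
in the unknowns $(g,z)\in\Mat_n(O)\times O$. Each finite subsystem has a solution by the choice of $b$. Since $C$ is adequate, the whole system has a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Let $g$ be a minimizer as in Proposition~\ref{prop:min}, and let $\Lambda$ be the $O$-span of the basis $gu$. The module $(\Lambda A)^m$ is finitely generated and torsion-free, hence free of rank $h$. The surjection $P\to(\Lambda A)^m$ determines a vector $\Theta\in W$ of norm one which is proportional to $g\Phi$. We denote reduction modulo $\fm_C$ by a bar.

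Let $F$ be an algebraic closure of $\wt C$, and suppose that $X_\Lambda\otimes F$ has a closed point $z$ whose local ring $(B,\fm)$ has multiplicity greater than $(d+1)!$. After a linear change of the $X_i$ over $F$, we may assume that $X_1,\dots,X_{n-1}$ vanish at $z$. Choose $Y_t$ not vanishing at $z$, and take the weights $(0,\dots,0,1)$. Division by $(X_nY_t)^m$ gives a map
\[
Q=(\Lambda A)^m\otimes_OF\longrightarrow B.
\]
Its image contains all polynomials of degree at most $m$ in the affine coordinates, so $Q\to B/\fm^j$ is surjective for $j\le m$. Moreover $Q_{\le\ell}$ maps into $\fm^{m-\ell}$ for $\ell<m$. Thus
\[
\sum_{\ell\ge0}\dim(Q/Q_{\le\ell})\ge\sum_{j=1}^m\length(B/\fm^j)>\nu
\]
by Lemma~\ref{lem:macaulay}. By Lemma~\ref{lem:weight}, our cocharacter drives $\bar\Theta$ to zero. It also has a limit on $\bar g$, since its weights are nonnegative. So the closure of the orbit of $(\bar g,\bar\Theta)$ meets $\Mat_n\times\{0\}$.

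The field $\wt C$ is perfect. Recollection~\ref{rec:kempf} therefore supplies a cocharacter $\lambda$ over $\wt C$ such that $\lambda(\tau)\bar g$ has a limit and $\lambda(\tau)\bar\Theta\to0$. Multiplying $g$ and $\Theta$ by an element of $\GL_n(O)$, we may assume that $\lambda$ is diagonal, and so defined over $O$. The entries of $g$ of negative weight then lie in $\fm_C$, as do the coordinates of $\Theta$ of nonpositive weight. For $c\in C$ with $|c|<1$ sufficiently close to $1$, it follows that $\lambda(c)g\in\Mat_n(O)$ and $\|\lambda(c)\Theta\|<1$. This contradicts the minimality of $g$.

We have bounded the multiplicities at the closed points of $X_\Lambda\otimes F$. The same bound holds at the closed points of $X_\Lambda\otimes\wt C$, because $F/\wt C$ is separable. It then holds at all points, since multiplicity does not increase under generization on an equidimensional scheme of finite type over a field \cite[Theorem 40.1]{Nag62}.
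\end{proof}

\subsection{Elimination of ramification}\label{ssec:ram}

Now let $K$ be a valued extension of $C$, put $r=\trdeg(\wt K/\wt C)\le d$, and assume $p>(d+1)!$.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Choose the generators $a_j$ in $K^\circ$, in such a way that their residues contain a transcendence basis of $\wt K/\wt C$. Let $X=X_\Lambda$ be as in Theorem~\ref{thm:mult}, and let $z\in X\otimes\wt C$ be the center of $K^\circ$. The image of $z$ in $\bb P^s_O$ lies in the chart $Y_0\ne0$, so all $a_j$ belong to $\cO_{X,z}$. Hence $\trdeg(\kappa(z)/\wt C)=r$, and the local ring $\bar B=\cO_{X,z}/\fm_C\cO_{X,z}$ has dimension $d-r$. Its multiplicity $e$ is less than $p$.

Choose $x_1,\dots,x_r\in\cO_{X,z}$ lifting a separating transcendence basis of $\kappa(z)$ over the perfect field $\wt C$. Choose $x_{r+1},\dots,x_d\in\cO_{X,z}$ lifting generators of a reduction of the maximal ideal of $\bar B$; these exist because $\kappa(z)$ is infinite \cite[Theorem 14.14]{Mat86}. The $x_i$ define a morphism from a neighborhood of $z$ to $\bb A^d_O$. It sends $z$ to the generic point $w_0$ of $\{x_{r+1}=\dots=x_d=0\}\subseteq\bb A^d_{\wt C}$. It is quasi-finite at $z$, and $\kappa(z)/\kappa(w_0)$ is separable.

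Form the strict henselizations $S=\cO^{\sh}_{\bb A^d_O,w_0}$ and $B=\cO^{\sh}_{X,z}$ with respect to a separable closure of $\wt K$. By Zariski's main theorem $B$ is finite over $S$, and the two rings have the same residue field. The ring $\bar S=S/\fm_CS$ is regular local with parameters $x_{r+1},\dots,x_d$. So the rank of $B/\fm_CB$ over $\bar S$ is the multiplicity of the ideal $(x_{r+1},\dots,x_d)\subset\bar B$, which is $e$ \cite[Theorems 14.8 and 14.13]{Mat86}. The ring $S$ is a normal domain. Applying Nakayama's lemma at its prime $\fm_CS$, we obtain
\begin{equation}\label{eq:degree}
\dim_{\Frac S}(B\otimes_S\Frac S)\le e<p.
\end{equation}

Put $L=C(x_1,\dots,x_d)$. The inclusion $\cO_{X,z}\subseteq K^\circ$ extends to a map $B\to K^{\sh}$ taking $S$ into $L^{\sh}$. As $B$ is finite over $S$, the field $K$ is algebraic over $L$. So the $x_i$ are algebraically independent, and hence $S\to L^{\sh}$ is injective. The $L^{\sh}$-span of the image of $B$ is then a field containing $K$, and by \eqref{eq:degree} its degree over $L^{\sh}$ is less than $p$. On the other hand, $L^{\sh}$ is henselian with divisible value group $\bb R_{>0}$ and separably closed residue field. By Ostrowski's lemma, the degree of a finite extension of a henselian field is the product of the ramification index, the residue degree, and a power of $p$ (see \cite{Kuh00}). Every finite extension of $L^{\sh}$ thus has $p$-power degree, and we conclude that $K\subseteq L^{\sh}$.
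\end{proof}

We will use the theorem in the following form.

\begin{corollary}\label{cor:smoothcenter}
There are an integral smooth affine $O$-scheme $N$ of relative dimension $d$, a point $w\in N\otimes\wt C$ with $\trdeg(\kappa(w)/\wt C)=r$, and a $C$-embedding of the function field $K_1$ of $N$ into $K^{\hh}$, such that $K_1^\circ$ dominates $\cO_{N,w}$ and $K_1^{\hh}=K^{\hh}$.
\end{corollary}
\begin{proof}
Keep the notation of the last proof. The extension $K^{\hh}/L^{\hh}$ is finite and unramified, so $\wt K=\wt L(\alpha)$ with $\alpha$ separable over $\wt L$. The field $\wt K$ is algebraic over $\kappa(w_0)$. Replacing $\alpha$ by $\alpha^{p^j}$ for large $j$, we may assume that $\alpha$ is separable over $\kappa(w_0)$. Choose an \'etale map $N\to\bb A^d_O$, with $N$ affine and integral, and a point $w$ over $w_0$ with residue field $\kappa(w_0)(\alpha)$. By Hensel's lemma, $\Spec (K^{\hh})^\circ\to\bb A^d_O$ lifts to $N$ with the closed point going to $w$. This embeds $K_1$ into $K^{\hh}$ over $L$. Now $K_1^{\hh}$ is a subextension of the unramified extension $K^{\hh}/L^{\hh}$ with residue field $\wt K$, so it equals $K^{\hh}$.
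\end{proof}

\section{The Vanishing Theorem}\label{sec:vanishing}

In this section we prove Theorem~\ref{thm:C}. Let $E$ be an excisive theory over $k$ which vanishes on smooth schemes, and hence on all the rings of Recollection~\ref{rec:indsmooth}.

\subsection{Vanishing over an adequate field}

Fix an adequate field $C$, put $O=C^\circ$, and choose a nonzero $\pi\in\fm_C$. We begin by removing the contributions of the two fibers of an $O$-scheme.

\begin{construction}
For an $O$-scheme $T$, set
\[
E^\natural(T)=\fib\bigl(E(T)\to E(T\otimes_OC)\oplus E(T\otimes_O\wt C)\bigr).
\]
This is a theory over $O$, since the diagrams in Definition~\ref{def:theory}\,(a)--(c) are stable under base change. By construction it vanishes on $C$-schemes and on $\wt C$-schemes. It vanishes on localizations of smooth $O$-algebras as well, because $O$, $C$, and $\wt C$ are ind-smooth over $k$.
\end{construction}

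\begin{lemma}\label{lem:natural}
Let $R$ be a henselian valuation ring over $O$. If $\pi$ is zero or invertible in $R$, then $E^\natural(R)=0$. Otherwise put $\fp=\bigcap_j\pi^jR$ and $\fq=\sqrt{\pi R}$. Then $R_\fq/\fp$ is the valuation ring of a henselian valued field $\kappa(\fp)\supseteq C$ with residue field $\kappa(\fq)$, and $E^\natural(R)\simeq E(R_\fq/\fp)$.
\end{lemma}
\begin{proof}
In the first case $R$ is an algebra over $\wt C$ or over $C$. In the second, $\fp\subset\fq$ are adjacent primes, so $R_\fq/\fp$ has rank one, and it dominates $O$. Localizations and prime quotients of henselian valuation rings are henselian \cite[Lemma 3.3.5]{EHIK21a}. Finally $R\otimes C=R_\fp$ and $(R\otimes\wt C)_{\mathrm{red}}=R/\fq$, so Lemma~\ref{lem:split} applies.
\end{proof}

\begin{theorem}\label{thm:overC}
Assume $p>(d+1)!$. Then $E(K^\circ)=0$ for every henselian valued field $K\supseteq C$ with $\trdeg(K/C)\le d$.
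\end{theorem}
\begin{proof}
Put $n=\trdeg(K/C)$ and $r=\trdeg(\wt K/\wt C)\le n$. If $n=0$, then $K$ is perfect and $K^\circ$ is ind-smooth. For $n\ge1$ we use induction on $n$ and, for fixed $n$, descending induction on $r$. The inductive hypotheses have two consequences.
\begin{enumerate}[label=(\roman*)]
\item $E^\natural(T)=0$ for every $T$ essentially of finite type over $O$ with $\delta(T)\le n$.
\item $E^\natural(B)=0$ for every local ring $B$ essentially of finite type over $O$ with $\delta(\Spec B)\le n+1$ whose residue field $\kappa$ has $\delta(\kappa)>r$.
\end{enumerate}
To see this we apply Proposition~\ref{prop:detect}. By Lemma~\ref{lem:natural}, we need only consider henselian valuation rings $R$ in which $\pi$ is neither zero nor invertible, and we must show that $E(R_\fq/\fp)=0$. In case (i) we have $\trdeg(\kappa(\fp)/C)\le\trdeg(\Frac R/C)\le n-1$, so the first induction applies. In case (ii) we have $\trdeg(\kappa(\fp)/C)\le n$. Moreover $\fq$ lies over a point of the special fiber of $\Spec B$, which generizes the closed point, so $\trdeg(\kappa(\fq)/\wt C)\ge\delta(\kappa)>r$. Hence one of the two inductions applies.

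Since $E$ is finitary, we may assume that $K$ is the henselization of a finitely generated extension of $C$, with the same $n$ and $r$. Choose $N$, $w$, and $K_1$ as in Corollary~\ref{cor:smoothcenter}, and put $S=\cO_{N,w}$. Then $E^\natural(S)=0$ and $\delta(\Spec S)=n+1$.

Let $Y\to\Spec S$ be the blow-up of a nonzero finitely generated ideal. Its center and the preimage of its center have $\delta\le n$, so (i) gives $E^\natural(Y)\simeq E^\natural(S)=0$. The closed points $y$ of $Y$ are the closed points of the fiber over $w$, and they satisfy $\delta(\kappa(y))=r$. Every other point is a proper generization of one of these, so $E^\natural$ vanishes on its local ring by (ii). Lemma~\ref{lem:sky} now yields
\[
\bigoplus_{y\text{ closed}}\pi_*E^\natural(\cO_{Y,y})\cong\pi_*E^\natural(Y)=0.
\]

Next let $B$ be the local ring of an \'etale neighborhood of a closed point $y$, with trivial residue extension. By (ii), $E^\natural$ vanishes on all local rings of the punctured spectra of $\cO_{Y,y}$ and $B$. By Lemma~\ref{lem:sky} it vanishes on the punctured spectra themselves. Nisnevich excision gives $E^\natural(B)\simeq E^\natural(\cO_{Y,y})=0$, and passing to the colimit we find $E^\natural(\cO^{\hh}_{Y,y})=0$.

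Finally, the center $y$ of $K_1^\circ$ on $Y$ lies over $w$, and its residue field embeds into $\wt K$, which is algebraic over $\kappa(w)$. So $y$ is closed. As $Y$ varies we have $K_1^\circ=\colim\cO_{Y,y}$, and hence $K^\circ=\colim\cO^{\hh}_{Y,y}$. Therefore $E(K^\circ)\simeq E^\natural(K^\circ)=0$.
\end{proof}

\subsection{Vanishing over the ground field}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $V\supseteq k$ be a valuation ring of transcendence degree at most $d$. It has finite rank, and the residue fields of its primes also have transcendence degree at most $d$. By Lemma~\ref{lem:split} we may assume that $V=K^\circ$ for a valued field $K$. If $V$ is discrete, then it is ind-smooth. Otherwise, let $C\subseteq\Omega_K$ be the adequate field of Lemma~\ref{lem:adequate}, and let $K'\subseteq\Omega_K$ be the henselization of the compositum $KC$. Then $\trdeg(K'/C)\le d$, so $E(K'^\circ)=0$ by Theorem~\ref{thm:overC}. The composite
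\[
\pi_*E(K^\circ)\to\pi_*E(K'^\circ)\to\pi_*E(\Omega_K^\circ)
\]
is injective by Proposition~\ref{prop:inject}, whence $E(V)=0$. The statement for schemes follows from Proposition~\ref{prop:detect} with $O=k$.
\end{proof}

\begin{remark}
The inequality $p>(d+1)!$ was used only at the end of the proof of Theorem~\ref{thm:D}. For smaller primes, \eqref{eq:degree} still bounds the degree of $KL^{\sh}/L^{\sh}$ by $(d+1)!$, but we cannot exclude that this extension is nontrivial.
\end{remark}

\section{Duality for Motivic Spectra}\label{sec:duality}

We now attach an excisive theory to each compact motivic spectrum and deduce the main theorems.

\subsection{The base change defect}

\begin{recollection}\label{rec:SH}
We use the following properties of $\SH$; see \cite{Ayo07} and, for non-noetherian schemes, \cite[Appendix C]{Hoy14}.
\begin{enumerate}
\item $\SH(T)$ is compactly generated by the Tate twists of suspension spectra of smooth $T$-schemes. The functor $\SH$ is a Nisnevich sheaf, and $T\mapsto\Hom(M_T,M'_T)$ is finitary when $M$ is compact.
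\item For complementary closed and open immersions $i$ and $j$ there is a cofiber sequence $j_!j^*\to\mathrm{id}\to i_*i^*$. Pushforward along a projective morphism satisfies base change and the projection formula.
\item If $f$ is smooth, then $f^*$ preserves internal mapping objects. If $f$ is also separated, then the left adjoint of $f^*$ is $f_!\Sigma^{T_f}$, where $\Sigma^{T_f}$ is the Thom twist by the tangent bundle.
\item $\SH$ takes Milnor squares to cartesian squares of $\infty$-categories \cite[Theorem 1.1]{EHIK21b}. This applies to the squares of Definition~\ref{def:theory}\,(d).
\end{enumerate}
\end{recollection}

\begin{construction}
For a compact $M\in\SH(k)$ and a $k$-scheme $T$, the base change map $(M^\vee)_T\to(M_T)^\vee$ induces a map on global sections. We put
\[
E_M(T)=\cofib\bigl(\Hom(\unit_T,(M^\vee)_T)\to\Hom(M_T,\unit_T)\bigr).
\]
\end{construction}

\begin{lemma}\label{lem:EM}
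$E_M$ is an excisive theory over $k$ which vanishes on smooth schemes.
\end{lemma}
\begin{proof}
Both terms have the form $T\mapsto\Hom(A_T,B_T)$ with $A$ compact. Such a functor satisfies conditions (a), (b), and (d) of Definition~\ref{def:theory} by Recollection~\ref{rec:SH}\,(a) and (d). For condition (c) we follow \cite{Cis13}. The square formed by $B_T$ and the pushforwards of $B_{T'}$, $B_Z$, and $B_{T'\times_TZ}$ becomes cartesian on $Z$ and on $T\setminus Z$, by projective base change. It is therefore cartesian by localization. The vanishing on smooth schemes is Recollection~\ref{rec:SH}\,(c).
\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose that $E_M(X)=0$ for every compact $M\in\SH(k)$ and every projective $k$-scheme $X$ of dimension at most $d$. Then the conclusions of Theorem~\ref{thm:A} hold in dimension at most $d$.
\end{proposition}
\begin{proof}
First let $f\colon X\to\Spec k$ be projective of dimension at most $d$, and put $M=f_*\unit$. Embed $X$ into $\bb P^n_k$. By localization and Recollection~\ref{rec:SH}\,(c), $M$ is the cofiber of a map between Thom spectra over $\bb P^n_k\setminus X$ and $\bb P^n_k$, so it is compact. By adjunction and the projection formula, the map defining $E_M(X)$ is the map
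\[
\Hom(\unit,M^\vee\otimes f_*\unit)\to\Hom(M,f_*\unit)
\]
induced by evaluation. It is an equivalence by hypothesis. The identity of $M$ thus comes from a map $\unit\to M^\vee\otimes M$, which is to say that $M$ is dualizable \cite[III.1]{LMS86}.

Dualizable objects form a thick subcategory. An affine $k$-scheme of finite type is the complement of a closed subscheme in a projective scheme of the same dimension, and every $X$ as in Theorem~\ref{thm:A} has a finite stratification by affine schemes. Localization therefore shows that $f_!\unit$ is dualizable. If $X$ is smooth with trivial tangent bundle, then $\Sigma^\infty X_+$ is a twist of $f_!\unit$. A general smooth $X$ is covered by finitely many open subschemes of this kind, and we conclude by Mayer--Vietoris.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:EM} and Theorem~\ref{thm:C}, the hypothesis of Proposition~\ref{prop:criterion} is satisfied.
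\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(a) Symmetric monoidal functors preserve duals of dualizable objects, which gives one implication. Conversely, the condition on base change implies that each $E_M$ vanishes on valuation rings of rank one. By Lemma~\ref{lem:split} it vanishes on all valuation rings of finite transcendence degree, and by Proposition~\ref{prop:detect} on all $k$-schemes of finite type. Proposition~\ref{prop:criterion} shows that the compact generators of $\SH(k)$ are dualizable, and hence so is every compact object.

(b) A valuation ring of transcendence degree at most $d$ is the filtered union of its intersections with finitely generated subfields. So each $E_M$ vanishes on it, and Propositions~\ref{prop:detect} and~\ref{prop:criterion} apply.
\end{proof}

We close with the standard consequences of dualizability, which now hold with no prime inverted.

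\begin{corollary}
Assume $p>(d+1)!$ or the hypothesis of Theorem~\ref{thm:B}\,\textup{(b)}. Let $f\colon X\to\Spec k$ be separated, of finite type, and of dimension at most $d$.
\begin{enumerate}
\item The Borel--Moore motive $f_*f^!\unit$ is compact, and its dual is $f_!\unit$.
\item If $X$ is smooth, then $f_*\unit$ is compact, and the K\"unneth map $f_*\unit\otimes M\to f_*f^*M$ is an equivalence for every $M\in\SH(k)$.
\item If $X$ is smooth, then its motive is dualizable in Voevodsky's category $\mathrm{DM}(k;\bb Z)$, and in modules over any commutative algebra in $\SH(k)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Dualizable objects are compact because the unit is. For (a), note that $f_*f^!\unit\simeq(f_!\unit)^\vee$. For (b), $f_*f^*M$ is the internal mapping object from $\Sigma^\infty X_+$ to $M$. For (c), the motives in question are images of $\Sigma^\infty X_+$ under symmetric monoidal functors.
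\end{proof}

\end{document}
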